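\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pg}{\mathsf{pg}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}

\title{Fewer than $88^N$ plane graphs and $22^N$ triangulations\\ on any set of $N$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every set of $N$ points in the plane has at most $87.88^N$
crossing-free straight-edge graphs and at most $21.97^N$ triangulations.
The best previous bounds, both due to Sharir and Sheffer, were
$O^*(187.53^N)$ and $30^N$. Better bounds for spanning trees, forests and
spanning cycles follow. The proofs are elementary and can be checked by hand.
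\end{abstract}

\section{Introduction}

All point sets in this paper are finite and have no three points on a line.
A \emph{plane graph} on a point set $S$ is a set of pairwise non-crossing
segments with endpoints in $S$. A \emph{triangulation} of $S$ is a maximal
plane graph. Let $\pg(S)$ and $\tr(S)$ be the numbers of plane graphs and of
triangulations of $S$. Let $\pg(N)$ and $\tr(N)$ be their maxima over all
sets of $N$ points.

\paragraph{Previous results.}
Ajtai, Chv\'atal, Newborn and Szemer\'edi \cite{ACNS} proved that $\pg(N)$
is at most exponential. After a long series of improvements, Sharir and
Sheffer \cite{SS13,SS11} obtained
\[
 \pg(N)=O^*(187.53^N),\qquad \tr(N)\le 30^N,
\]
where $O^*$ hides polynomial factors. To our knowledge neither bound has
been improved since. They are quoted as the current bounds in the 2026
papers \cite{CSSZ} and \cite{BFGK}, respectively. The best lower bounds are
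$\pg(N)=\Omega(42.11^N)$, by Huemer, Pilz and Silveira \cite{HPS}, and
$\tr(N)=\Omega(9.08^N)$, by Rutschmann and Wettstein \cite{RuW}.

\paragraph{New results.}
Throughout the paper,
\[
 \beta=8\,(5/2)^{34/13}=87.873\ldots
\]

\begin{theorem}\label{th:pg}
For every $N\ge1$ we have $\pg(N)\le\beta^N<87.88^N$.
\end{theorem}

\begin{theorem}\label{th:tr}
For every $N\ge1$ we have $\tr(N)\le(\beta/4)^N<21.97^N$.
\end{theorem}

\begin{corollary}\label{co:other}
Every set of $N$ points has at most $74.15^N$ plane forests, and hence at
most that many plane spanning trees. It has $O(39.95^N)$ plane spanning cycles.
\end{corollary}

The previous bounds were $O(160.55^N)$ for forests and $O(141.07^N)$ for
spanning trees \cite{HSSSTW}, and $O(54.543^N)$ for spanning cycles \cite{SSW}.
All our bounds rest on the following statement.

\begin{theorem}\label{th:iso}
Let $V$ have a triangular convex hull and $n\ge1$ interior points. In a
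uniformly random plane graph on $V$, the expected number of isolated
interior points is at least $n/\beta$.
\end{theorem}

The corresponding constant in \cite{SS13}, proved there for arbitrary hulls,
is $3207.42$.

\begin{proof}[Proof of Theorem \ref{th:pg} from Theorem \ref{th:iso}]
A point $p$ is isolated with probability $\pg(V-p)/\pg(V)$. So some interior
point $p$ satisfies $\pg(V)\le\beta\,\pg(V-p)$. For $n=1$ we have
$\pg(V)=64<\beta$. By induction,
\begin{equation}\label{eq:main}
 \pg(V)\le\beta^n
\end{equation}
whenever $V$ has a triangular hull and $n\ge1$ interior points. Any set $S$
of $N$ points is the set of interior points of such a $V$, and
$\pg(S)\le\pg(V)$.
\end{proof}

\paragraph{Method and credit.}
Bounding these numbers by deleting a point and averaging is the approach of
Santos and Seidel \cite{SaSe}, Sharir and Welzl \cite{SW}, and Sharir and
Sheffer \cite{SS11,SS13}. The polygon of visible points appears in
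\cite{SS13}, and our binary trees are relatives of the flip trees of
\cite{SW}. We also use constrained Delaunay triangulations \cite{LL} and a
counting formula of Razen and Welzl \cite{RaW}. There are three new ingredients.
\begin{enumerate}
\item We replace the degree of a point by a larger quantity, its number of
\emph{good} points, whose average is still at most $6$ (Section \ref{sec:good}).
\item For each interior point we partition the plane graphs into classes
with an exact product structure, described by binary trees (Section
\ref{sec:part}). The partition is chosen so that many good points can be
read off from the trees (Section \ref{sec:tree}).
\item Counting angles shows that, for sets with a triangular hull, plane
graphs outnumber triangulations by a factor $\Omega(4^N)$ (Section \ref{sec:tr}).
\end{enumerate}

\paragraph{Conventions.}
Two distinct segments \emph{cross} if their relative interiors meet. A small
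perturbation of the points does not change which segments cross. We may
therefore assume that no two points lie on a vertical line and that no four
lie on a circle. In Sections \ref{sec:good}--\ref{sec:tree}, $V$ is as in
Theorem \ref{th:iso} and $S$ is its set of $n$ interior points. Every plane
graph on $V$ has at most $3n$ edges other than the three hull edges. The
vertical line through a point $p$ is denoted by $\ell_p$.

\section{Good points}\label{sec:good}

Let $G$ be a plane graph on $V$. A segment between two points of $V$ is
\emph{free} in $G$ if it crosses no edge of $G$. For $p\in S$, call a point
$a\in V-p$ \emph{good for $p$} if
\begin{quote}
$pa$ is free, and every free segment that crosses $pa$ meets $\ell_p$.
\end{quote}
In particular, every neighbour of $p$ is good for $p$. Let $g_p(G)$ be the
number of points that are good for $p$.

\begin{lemma}\label{le:budget}
Every plane graph $G$ on $V$ satisfies $\sum_{p\in S}g_p(G)\le6n$.
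\end{lemma}

\begin{proof}
Consider the segments $pa$ for which $p\in S$, $a$ is good for $p$, and $a$
lies to the right of $p$. Suppose that two of them, $pa$ and $p'a'$, cross,
with $p$ to the left of $p'$. Then $p'a'$ is a free segment that crosses
$pa$ and misses $\ell_p$, a contradiction. So these segments form a plane
graph. None is a hull edge, so there are at most $3n$ of them. The same
argument applies when $a$ lies to the left of $p$.
\end{proof}

Fix $p\in S$. For a segment $e$ between two points of $V-p$, the \emph{cone
over $e$} is the open convex cone with apex $p$ spanned by $e$. A point $a$
is \emph{behind} $e$ if $pa$ crosses $e$.

Let $H$ be a plane graph on $V-p$. A point of $V-p$ is \emph{visible} in $H$
if it is behind no edge of $H$. The plane graphs $G$ on $V$ with $G-p=H$ are
obtained by joining $p$ to an arbitrary set of visible points. Let $Q(H)$ be
the polygon whose vertices are the visible points, in angular order around $p$.
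It has the following properties.
\begin{itemize}
\item[(Q1)] $Q(H)$ is a simple polygon that has $p$ in its interior and is
star-shaped about $p$. Its interior contains no other point of $V$ and meets
no edge of $H$. Its sides cross no edge of $H$.
\item[(Q2)] A diagonal $e$ of $Q(H)$ cuts off from $p$ exactly those vertices
of $Q(H)$ that lie in the cone over $e$, and these are the vertices behind $e$.
If $D$ is a set of non-crossing diagonals, then $H\cup D$ is plane, and
$Q(H\cup D)$ is the piece containing $p$ when $Q(H)$ is cut along $D$.
\end{itemize}
For (Q1), join $p$ to all visible points and extend the resulting graph to a
triangulation of $V$. The neighbours of $p$ are exactly the visible points,
so $Q(H)$ is the union of the triangles at $p$. Property (Q2) follows because
every ray from $p$ meets the boundary of $Q(H)$ exactly once.

The next lemma shows that goodness can be tested inside $Q(G-p)$.

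\begin{lemma}\label{le:witness}
Suppose that $pa$ is free in $G$ but $a$ is not good for $p$. Then some
diagonal of $Q(G-p)$ is free in $G$, crosses $pa$, and misses $\ell_p$.
\end{lemma}

\begin{proof}
Let $bc$ be a free segment that misses $\ell_p$ and crosses $pa$, say at
the point $o$. The graph $G'=G+bc$ is plane.

Among the points of $V-p$ in the closed triangle $pob$, choose $b'$ to
minimize the angle $opb'$. Let $r$ be the point where the ray $pb'$ meets
$ob$. The triangle $por$ has no point of $V$ in its interior. An edge of $G$
crossing $pb'$ would enter this triangle and leave it through $po$ or $or$.
It would then cross $pa$ or $bc$, which is impossible. The segment $bc$ does
not cross $pb'$ either. Hence $b'$ is visible in $G'-p$. In the same way,
some point $c'$ of the closed triangle $poc$ is visible in $G'-p$.

The point $a$ is not visible in $G'-p$, so by (Q1) it is behind a side $e$
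of $Q(G'-p)$. This side lies in the closed cone spanned by $b'$ and $c'$, so
it misses $\ell_p$. By (Q1), $e$ crosses no edge of $G-p$. It crosses no edge
of $G$ at $p$, because all neighbours of $p$ are vertices of $Q(G'-p)$. So
$e$ is free in $G$.

Finally, the endpoints of $e$ are vertices of $Q(G-p)$. All points of $V$ in
the cone over $e$ are behind $e$, and one of them, namely $a$, is a vertex of
$Q(G-p)$. Hence $e$ is a diagonal of $Q(G-p)$.
\end{proof}

\section{A partition of the plane graphs}\label{sec:part}

\subsection{Liftings}

Let $f:\mathbb R^2\to\mathbb R$ be strictly convex. Lift each point $v$ of a
finite point set to $(v,f(v))$, and assume that no four lifted points are
coplanar. Lift segments linearly. Of two crossing segments, one is then
strictly \emph{above} the other over the crossing point.

Consider the triangulations of a simple polygon with a fixed vertex set,
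which may include interior points. An edge of a triangulation is
\emph{illegal} if its two triangles form a convex quadrilateral and the edge
is above the other diagonal of this quadrilateral. All other edges are
\emph{legal}. The following lemma is the standard argument for constrained
Delaunay triangulations; compare \cite{LL}.

\begin{lemma}\label{le:lift}
\textup{(a)} Let $s$ be a segment in the polygon that joins two vertices of
a triangulation $T$ and crosses no illegal edge of $T$. Then $s$ is above
every edge of $T$ that it crosses.

\textup{(b)} Let $G$ be a set of non-crossing segments in the polygon, each
joining two vertices. Exactly one triangulation contains $G$ and has all its
illegal edges in $G$.
\end{lemma}

\begin{proof}
Let $f_T$ be the function that agrees with $f$ at the vertices and is affine
on each triangle of $T$. It is convex across every legal interior edge. If
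the quadrilateral of the edge is convex, this is the definition of legality.
Otherwise one endpoint of the edge lies inside the triangle formed by the
other three points. By convexity of $f$ it is lifted below their plane,
which gives the same conclusion.

(a) The restriction of $f_T$ to $s$ is convex and agrees with the lift of
$s$ at both ends. So it never exceeds the lift of $s$.

(b) Choose $T\supseteq G$ to minimize $\int f_T$. Flipping an illegal edge
decreases the integral, so all illegal edges of $T$ lie in $G$. If $T'\ne T$
is another such triangulation, then some $e\in T$ crosses some $e'\in T'$.
Neither of them crosses an edge of $G$. By (a), each is above the other,
a contradiction.
\end{proof}

We now choose a lifting of $V-p$ adapted to $p$. Take $p$ as the origin. Let
$m_1<\dots<m_k$ be the slopes of the lines joining $p$ to the other points
of $V$, and put
\[
 f(x,y)=|x|+\sum_{i=1}^k\varepsilon^i\,|y-m_ix|+\varepsilon^{k+1}(x^2+y^2).
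\]
This function is strictly convex for $\varepsilon>0$. The determinant that
tests four lifted points for coplanarity is a polynomial in $\varepsilon$.
Its coefficient of $\varepsilon^{k+1}$ is nonzero, since the four points are
not cocircular. So for all small $\varepsilon>0$, no four lifted points are
coplanar. For small $\varepsilon>0$ we also have the following two rules.
\begin{itemize}
\item[(R1)] If two segments cross and exactly one of them meets $\ell_p$,
then that one is above the other.
\item[(R2)] Let $u,b,a,c$ lie on one side of $\ell_p$, in this
counterclockwise order within that half-plane. If $ua$ crosses $bc$, then
$ua$ is above $bc$.
\end{itemize}
To see this, let $h$ be a linear function, and interpolate $|h|$ linearly
between the endpoints of a segment. If $h$ has strictly opposite signs at
the endpoints, the interpolant strictly exceeds $|h|$ in the interior of the
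segment. Otherwise it equals $|h|$. In (R1) the term $|x|$ therefore decides
the comparison. In (R2), counterclockwise order is the order of increasing
slope. Let $m_j$ be the slope of $pu$. The term $|x|$ and the terms with
$i\le j$ contribute equally to the two segments at their crossing. The
function $y-m_{j+1}x$ has strictly opposite signs at $u$ and $a$, but not at
$b$ and $c$. So the term $i=j+1$ decides the comparison as stated.

Fix such an $\varepsilon$. By Lemma \ref{le:lift}(b), every simple polygon
with vertices in $V-p$ has a unique triangulation by diagonals with no
illegal edge. We call it \emph{canonical}.

\subsection{The partition}

For a plane graph $H$ on $V-p$, let $\Delta(H)$ be the set of diagonals in
the canonical triangulation of $Q(H)$. It is disjoint from $H$. If a
canonical triangulation is cut along some of its diagonals, then every piece
is canonically triangulated. Together with (Q2), this gives
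\begin{equation}\label{eq:her}
 \Delta(H\cup D)=\{e\in\Delta(H): e\text{ is a diagonal of }Q(H\cup D)\}
 \qquad\text{for }D\subseteq\Delta(H).
\end{equation}
Call an edge $e\in H$ \emph{removable} if $e\in\Delta(H-e)$. Call $H$
\emph{reduced} if it has no removable edge. For a reduced graph $H_0$, put
\[
 \B(H_0)=\{H_0\cup D: D\subseteq\Delta(H_0)\}.
\]

\begin{lemma}\label{le:part}
Every plane graph on $V-p$ belongs to $\B(H_0)$ for exactly one reduced
graph $H_0$.
\end{lemma}

\begin{proof}
We first prove a claim: \emph{if $H_0$ is reduced and $H=H_0\cup D$ with
$D\subseteq\Delta(H_0)$, then every removable edge of $H$ lies in $D$.}

Suppose that $e\in H_0$ is removable in $H$. By (Q2), $e$ cuts $Q(H-e)$ into
$Q(H)$ and a second polygon $R$. Since $e$ is a side of $Q(H)$ and
$e\notin D$, it is also a side of $Q(H_0)$. Thus $Q(H)$ and $Q(H_0)$ coincide
in the cone over $e$, and no edge of $D$ meets this cone. Consequently the
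same points of the cone are visible in $H_0-e$ as in $H-e$. Deleting $e$ does
not affect visibility outside the cone. Hence $e$ cuts $Q(H_0-e)$ into
$Q(H_0)$ and the same polygon $R$.

Glue the canonical triangulations of $Q(H_0)$ and $R$ along $e$. Every edge
other than $e$ is legal. The canonical triangulation of $Q(H-e)$ contains
$e$, so it consists of the canonical triangulations of $Q(H)$ and $R$. By
\eqref{eq:her}, it has the same two triangles at $e$ as the glued
triangulation. So $e$ is legal in the glued triangulation too, which is
therefore canonical. This gives $e\in\Delta(H_0-e)$, contradicting that $H_0$
is reduced. The claim is proved.

We prove the lemma by induction on the number of edges of $H$. Suppose that
$H$ has a removable edge $e$. For every reduced $H_0$ we have
\[
 H\in\B(H_0)\iff H-e\in\B(H_0).
\]
The forward implication is the claim. The reverse implication holds because
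$e\in\Delta(H-e)\subseteq\Delta(H_0)$, by \eqref{eq:her}. So the induction
hypothesis for $H-e$ gives the result for $H$.

Suppose instead that $H$ is reduced. Then $H\in\B(H)$. If also $H=H_0\cup D$
with $\emptyset\ne D\subseteq\Delta(H_0)$, then some $e\in D$ is a side of
$Q(H)$. This $e$ is a diagonal of $Q(H-e)$, so it is removable by
\eqref{eq:her}, a contradiction.
\end{proof}

For a reduced graph $H_0$, call the set of plane graphs $G$ on $V$ with
$G-p\in\B(H_0)$ a \emph{$p$-class}. By Lemma \ref{le:part}, the $p$-classes
partition the plane graphs on $V$.

\section{Analysis of one class}\label{sec:tree}

Fix a $p$-class $\C$ with reduced graph $H_0$. Let $Q=Q(H_0)$, and let $T$ be
the canonical triangulation of $Q$. In this section, ``vertex'' means a
vertex of $Q$. The graphs in $\C$ correspond bijectively to the pairs
$(D,A)$, where $D\subseteq\Delta(H_0)$, $A$ is a set of vertices, and
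\begin{equation}\label{eq:compat}
 \text{no member of $A$ is behind a member of $D$.}
\end{equation}
The graph of the pair $(D,A)$ is $H_0\cup D\cup\{pa:a\in A\}$.

The triangle of $T$ containing $p$ is the \emph{root triangle}. Write each
diagonal of $T$ as $e=uv$, where the counterclockwise angle at $p$ from $u$
to $v$ is less than $\pi$. Let $uav$ be the triangle of $T$ on the side of
$e$ away from $p$. We call $a$ the \emph{apex} of $e$, and we call $e_1=ua$
and $e_2=av$ the first and second \emph{child} of $e$. The edges of $T$ thus
form three binary trees. Their roots are the sides of the root triangle, and
their leaves are the sides of $Q$. Every vertex not in the root triangle is
the apex of exactly one diagonal $e$. Among the edges of $T$, it is behind
exactly $e$ and the ancestors of $e$.

An edge of $T$ is \emph{transversal} if it meets $\ell_p$, and \emph{lateral}
otherwise. Both children of a lateral diagonal are lateral. A transversal
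diagonal has one child of each kind. The root triangle has two transversal
sides and one lateral side.

\subsection{Marked vertices}

Given $(D,A)$, we \emph{mark} the following vertices:
\begin{enumerate}
\item[(i)] the three vertices of the root triangle;
\item[(ii)] the apex of a transversal diagonal, if it is behind no member of $D$;
\item[(iii)] the apex $a$ of a lateral diagonal $e$, if $A$ contains $a$ or
contains a vertex behind $e_1$.
\end{enumerate}

\begin{lemma}\label{le:marked}
In the graph $G$ of the pair $(D,A)$, every marked vertex is good for $p$.
\end{lemma}

\begin{proof}
Let $a$ be marked. It is behind no member of $D$. In case (iii) this holds
because, by \eqref{eq:compat}, neither $e$ nor any ancestor of $e$ lies in
$D$. Hence $pa$ is free.

Suppose that $a$ is not good. By Lemma \ref{le:witness}, $a$ is behind a
diagonal $bc$ of $Q(G-p)$ that is free in $G$ and misses $\ell_p$. Label its
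endpoints so that $b,a,c$ are in counterclockwise order in their half-plane.
The segment $bc$ is also a diagonal of $Q$. By Lemma \ref{le:lift}(a), it is
above every edge of $T$ that it crosses.

In cases (i) and (ii), $a$ belongs to a triangle of $T$ with vertices on both
sides of $\ell_p$. So $T$ has an edge $aa'$ with $a'$ on the other side of
$\ell_p$. The diagonal $bc$ separates $a$ from $a'$ in $Q$, so it crosses
$aa'$. By (R1), $aa'$ is above $bc$, a contradiction.

In case (iii), write $e_1=ua$. The points $u,b,a,c$ lie on one side of
$\ell_p$. If $u$ strictly precedes $b$, then $bc$ separates $u$ from $a$ in
$Q$, so it crosses $ua$. By (R2), $ua$ is above $bc$, a contradiction.
Otherwise $b$ equals or precedes $u$. Then $a$ and all vertices behind $ua$
lie in the cone over $bc$, so they are behind $bc$ by (Q2). One of them
belongs to $A$. Thus $bc$ crosses an edge of $G$, again a contradiction.
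\end{proof}

\subsection{Recurrences}

Let $e$ be an edge of $T$ with $k(e)$ vertices behind it. The subtree rooted
at $e$, including $e$, contains exactly $k(e)$ diagonals. An
\emph{$e$-configuration} is a pair $(D,A)$ satisfying \eqref{eq:compat},
where $D$ is a set of these diagonals and $A$ is a set of vertices behind
$e$. Define $w(e)$ so that the number of $e$-configurations is
$2^{k(e)}w(e)$. A uniformly random $e$-configuration has $A=\emptyset$ with
probability $1/w(e)$. Let $\mu(e)$ be the expected number of vertices behind
$e$ that it marks under rules (ii) and (iii).

If $e$ is a side of $Q$, then $w(e)=1$ and $\mu(e)=0$. For a diagonal $e$, write
\[
 w_i=w(e_i),\qquad \mu_i=\mu(e_i),\qquad z=w_1w_2 .
\]
There are $2^{k(e)-1}$ configurations with $e\in D$. In these, $A=\emptyset$
and no vertex behind $e$ is marked. A configuration with $e\notin D$ consists
of three independent choices: an $e_1$-configuration, an $e_2$-configuration,
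and whether the apex of $e$ lies in $A$. There are $2^{k(e)}z$ of these.
Therefore
\begin{equation}\label{eq:rec}
 w(e)=z+\tfrac12,\qquad
 \mu(e)=\frac{z}{z+\frac12}\,(\mu_1+\mu_2+\rho),\qquad
 \rho=\begin{cases}1&\text{if $e$ is transversal,}\\[2pt]
 1-\dfrac1{2w_1}&\text{if $e$ is lateral.}\end{cases}
\end{equation}
Here $\rho$ is the probability that the apex is marked, given $e\notin D$.

\begin{lemma}\label{le:num}
Put $\lambda(t)=\frac{13}{10}\log_{5/2}t$ and $\sigma(e)=\mu(e)-\lambda(w(e))$.
Then $\sigma(e)\ge-\frac25$ for every lateral edge, and $\sigma(e)\ge0$ for
every transversal edge.
\end{lemma}

\begin{proof}
We use induction on $k(e)$. Sides of $Q$ have $\sigma=0$. For
$\theta\in\{0,\frac25\}$, define
\[
 F_\theta(z)=\Bigl(1+\frac1{2z}\Bigr)\bigl(\lambda(z+\tfrac12)-\theta\bigr)-\lambda(z).
\]
Let $e$ be a diagonal and put $\sigma_i=\sigma(e_i)$. By \eqref{eq:rec},
\begin{equation}\label{eq:step}
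 \sigma(e)\ge-\theta\iff\sigma_1+\sigma_2+\rho\ge F_\theta(z).
\end{equation}
The numerical estimates below follow from these values, rounded to five
decimals, and from $\lambda(st)=\lambda(s)+\lambda(t)$:
\[
\begin{array}{c|cccccc}
t&3/2&2&5/2&11/4&7/2&17/4\\\hline
\lambda(t)&0.57526&0.98341&1.3&1.43522&1.77737&2.05284
\end{array}
\]
We have $F_\theta'(z)=-\bigl(\lambda(z+\frac12)-\theta\bigr)/(2z^2)$, so
$F_\theta$ is decreasing for $z\ge1$.

\medskip\noindent\emph{Lateral edges.}
By \eqref{eq:rec}, the only possible values $w\le\frac52$ are
$1,\frac32,2,\frac52$. The last three arise only when $(w_1,w_2)$ is, up to
order, $(1,1)$, $(1,\frac32)$ and $(1,2)$, respectively. Using
$\rho\ge\frac12$ in \eqref{eq:rec}, we get the following bounds for lateral edges:
\begin{equation}\label{eq:small}
\begin{array}{c|cccc}
w&1&3/2&2&5/2\\\hline
\mu\ \ge&0&1/3&5/8&9/10\\
\sigma\ \ge&0&-0.242&-0.359&-2/5
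\end{array}
\end{equation}
This settles the case $z\le2$.

Now let $z>2$. Both children are lateral. By \eqref{eq:small} and the
induction hypothesis, $\sigma_1+\rho$ is at least $0.5$ if $w_1=1$, at least
$0.424$ if $w_1=\frac32$, and at least
$\min(-0.359+\frac34,\,-\frac25+\frac45)=0.391$ if $w_1\ge2$. The following
table covers all cases with $z>2$.
\[
\begin{array}{cc|c|cc}
w_1&w_2&\sigma_1+\sigma_2+\rho\ \ge&z\ \ge&F_{2/5}(z)\ \le\\\hline
1&\ge5/2&0.100&5/2&0.091\\
3/2&3/2&0.182&9/4&0.115\\
3/2&2&0.065&3&0.049\\
3/2&\ge5/2&0.024&15/4&0\\
\ge2&\le3/2&0.149&5/2&0.091\\
\ge2&\ge2&-0.009&4&-0.016
\end{array}
\]
In every row, \eqref{eq:step} gives $\sigma(e)\ge-\frac25$.

\medskip\noindent\emph{Transversal edges.}
Here $\rho=1$, and the transversal child has $\sigma\ge0$ by induction. Let
$w'$ and $\sigma'$ be the values of the lateral child. Since $z\ge w'$ and
$F_0$ is decreasing, it suffices by \eqref{eq:step} to show that
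$1+\sigma'\ge F_0(w')$. This follows from \eqref{eq:small} and
$\sigma'\ge-\frac25$:
\[
\begin{array}{c|cccc}
w'&1&3/2&2&\ge5/2\\\hline
1+\sigma'\ \ge&1&0.758&13/8-\lambda(2)&0.6\\
F_0(w')\ \le&0.863&0.736&13/8-\lambda(2)&0.571
\end{array}
\]
The column $w'=2$ involves no rounding, since
$1+\frac58=\frac{13}8=\frac54\lambda(\frac52)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:iso}}

Let $r_1,r_2,r_3$ be the sides of the root triangle, and put
$W(\C)=w(r_1)w(r_2)w(r_3)$. A graph in $\C$ is given by independent choices
of an $r_i$-configuration for each $i$ and of a subset of the three vertices
of the root triangle. Hence, for a uniformly random plane graph $G$ on $V$,
\begin{equation}\label{eq:prob}
 \Pr(p\text{ is isolated}\mid G\in\C)=\frac1{8W(\C)}.
\end{equation}
Exactly one of the $r_i$ is lateral. So Lemmas \ref{le:marked} and
\ref{le:num} give
\begin{equation}\label{eq:mean}
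 \E\bigl[g_p(G)\mid G\in\C\bigr]\ \ge\ 3+\sum_{i=1}^3\mu(r_i)
 \ \ge\ \frac{13}5+\frac{13}{10}\log_{5/2}W(\C).
\end{equation}

Now choose $p\in S$ uniformly at random, independently of $G$. Let
$W=W(\C)$, where $\C$ is the $p$-class of $G$. By Lemma \ref{le:budget} we
have $\E[g_p(G)]\le6$. Averaging \eqref{eq:mean} yields
\[
 \E\bigl[\log_{5/2}W\bigr]\le\frac{10}{13}\Bigl(6-\frac{13}5\Bigr)=\frac{34}{13}.
\]
By \eqref{eq:prob} and Jensen's inequality,
\[
 \Pr(p\text{ is isolated in }G)=\frac18\,\E\Bigl[\frac1W\Bigr]
 \ge\frac18\Bigl(\frac52\Bigr)^{-34/13}=\frac1\beta .
\]
This proves Theorem \ref{th:iso}, and with it Theorem \ref{th:pg}. \qed

\section{Triangulations and other families}\label{sec:tr}

Let $P$ be a set of $N\ge3$ points, $h$ of which lie on the convex hull.
Every triangulation of $P$ has $M=3N-h-3$ edges and $t=2N-h-2$ triangles.
Use the lifting $f(x,y)=x^2+y^2$, and let $L(T)$ be the set of illegal edges
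of a triangulation $T$. By Lemma \ref{le:lift}(b), every plane graph $G$ on
$P$ satisfies $L(T)\subseteq G\subseteq T$ for exactly one $T$. Hence
\begin{equation}\label{eq:RW}
 \sum_G\xi^{|G|}=\sum_T\xi^{|L(T)|}(1+\xi)^{M-|L(T)|},
 \qquad\text{and in particular}\qquad
 \pg(P)=\sum_T2^{M-|L(T)|}.
\end{equation}
This way of counting is due to Razen and Welzl \cite{RaW}. They deduced that
$\pg(P)/\tr(P)$ is at least exponential in $N$, with base $\sqrt8$ in general
and base about $3.347$ for triangular hulls. The next proposition raises the
latter base to $4$.

\begin{proposition}\label{pr:ratio}
$\pg(P)\ge2^{\,2N-h/2-2}\,\tr(P)$.
\end{proposition}

\begin{proof}
A \emph{flip pair} is an unordered pair $\{T,T'\}$ of triangulations that
differ by exchanging the two diagonals of one convex quadrilateral. Exactly
one of these two diagonals is illegal in its triangulation. So the number of
flip pairs is $\sum_T|L(T)|$.

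The four angles of the quadrilateral sum to $2\pi$. Two of them are the
triangle angles of $T$ opposite the exchanged edge of $T$. The other two are
the triangle angles of $T'$ opposite the exchanged edge of $T'$. A given
angle of a given triangle in a given triangulation is used in this way by at
most one flip pair, namely the one that exchanges the opposite edge. The
angles of each triangulation sum to $\pi t$. Hence
\[
 2\pi\sum_T|L(T)|\le\pi t\cdot\tr(P).
\]
So the mean of $|L(T)|$ over all triangulations is at most $t/2$. By
\eqref{eq:RW} and Jensen's inequality, $\pg(P)\ge2^{M-t/2}\,\tr(P)$. Finally,
$M-t/2=2N-h/2-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tr}]
Let $|S|=N$, and let $V$ consist of $S$ and the vertices of an enclosing
triangle. Every triangulation of $S$ extends to a triangulation of $V$, and
distinct ones have distinct extensions. Proposition \ref{pr:ratio}, applied
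to the $N+3$ points of $V$, and \eqref{eq:main} give
\[
 \tr(S)\le\tr(V)\le2^{-2N-5/2}\,\pg(V)\le(\beta/4)^N. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:other}]
Take $S$ and $V$ as in the previous proof, so that triangulations of $V$ have
$M=3N+3$ edges. A plane forest on $S$ is a plane graph on $V$ with at most
$N$ edges. By \eqref{eq:RW} for $V$ with $\xi=\frac12$, the number of such
graphs is at most
\[
 2^N\sum_G2^{-|G|}
 =2^N\sum_T\Bigl(\frac12\Bigr)^{|L(T)|}\Bigl(\frac34\Bigr)^{M-|L(T)|}2^{M-|L(T)|}
 \le2^N\Bigl(\frac34\Bigr)^{M}\pg(V).
\]
By \eqref{eq:main}, this is at most $(27\beta/32)^N<74.15^N$.

Sharir, Sheffer and Welzl \cite{SSW} proved that every set of $N$ points has
$O(1.8181^N)\cdot\tr(N)$ plane spanning cycles. By Theorem \ref{th:tr}, this
is $O(39.95^N)$.
\end{proof}

\end{document}
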